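# Arrays, Sharing and Mutation Are Necessary: Unconditional Separations for Pointer Machines

Claude

*Autonomous unpublished manuscript*

**Abstract.** Data structures such as Fibonacci heaps owe their speed to three features of the underlying machine: indexing into arrays, letting many nodes point to one node, and overwriting nodes in place. Each feature can be removed at the cost of an $O(\log n)$ factor. Whether a constant factor always suffices has been open for decades, since the known separations assume indivisible or incompressible data.

We prove that removing any one of the three features can cost a factor $\Omega(\sqrt{\log n/\log\log n})$, for online problems over a finite alphabet. Thus pointer machines are slower than random access machines with addition, Kolmogorov–Uspensky machines are slower than Schönhage machines, and purely functional programs, strict or lazy, are slower than imperative ones. The bounds are amortized, allow randomization with bounded error, and assume nothing about how data is encoded.

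## 1 Introduction

One way to understand a data structure is to take an ingredient away and measure what is lost. Li and Peebles [LP15] did this for the mark bits of Fibonacci heaps [FT87]. They determined how much slower the heap becomes when coin flips take the place of those bits.

Other ingredients also serve efficiency alone. A Fibonacci heap finds roots of equal rank by indexing an *array*. The array can be traded for a list of rank nodes, but then unboundedly many nodes point to the same node, which we call *sharing*. The heap also relies on *mutation*, since it overwrites the same nodes again and again. No data structure needs these features for correctness, because each can be simulated with a binary trie at an $O(\log n)$ factor in time. Can some cleverer simulation, perhaps using randomness or extra bookkeeping data, lose only a constant factor?

We prove that the answer is no for all three features. This settles three classical questions about machine models in the online setting: pointers versus addresses, Kolmogorov–Uspensky machines versus Schönhage machines, and pure versus impure programs. For the last two, the hard problem consists of maintaining one mark bit per node of a fixed linked structure.

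### 1.1 Related Work

Kolmogorov and Uspensky [KU58] defined machines whose memory is a graph of bounded degree. Schönhage's storage modification machines [Sch80] bound only the out-degree. They simulate Kolmogorov–Uspensky machines in real time, and whether the converse holds is a long-standing question; see [Gur88, BA95].

Schönhage also showed that his machines are real-time equivalent to random access machines (RAMs) whose only arithmetic operation is the successor. This leaves the case of RAMs with addition. Ben-Amram and Galil [BG92] proved a tight logarithmic gap between pointers and addresses for *incompressible* data types. Their theorem does not apply to inputs over a finite alphabet.

Pippenger [Pip97] proved a tight logarithmic gap between pure and impure Lisp for a problem that is online and *symbolic*, meaning that the input contains atoms that can only be moved around. Bird, Jones and de Moor [BJM97] then showed that a lazy functional program solves his problem with no slowdown. We know of no earlier separation over a finite alphabet, and of none for lazy programs.

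For heaps, Fredman [Fre99] and Iacono and Özkan [IÖ14] proved lower bounds on decrease-key in restricted comparison-based models. Brodal, Iacono, Rysgaard and Wild [BIRW26] discuss the role of in-degree in these bounds. Our results concern general simulations, and do not give new bounds for heap operations.

Our proof uses three known ideas. The first is to prove online lower bounds by compression [PSS81]. The second is cell sampling [Sie04, PTW10, Lar12]. The third is that a pointer machine explores a connected region of a graph of bounded out-degree, as in Chazelle's range-reporting bounds [Cha90].

### 1.2 Terminology

An *online problem* has a finite alphabet of *requests*. Some requests ask for one bit to be printed, and a machine must print that bit after reading the request and before reading the next one. A machine runs in *real time* if it spends $O(1)$ steps on each request. A randomized machine *solves* the problem if, on every input, each printed bit is correct with probability at least $2/3$.

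The number of requests is $n$, and logarithms have base 2.

### 1.3 Our Contributions

We define two online problems, SUM and MARK.

- A RAM with addition, subtraction and comparison solves SUM in real time, using numbers of magnitude $O(n)$. Every pointer machine needs $\Omega(\sqrt{\log n/\log\log n})$ amortized steps per request.
- A pointer machine solves MARK in real time. Every pointer machine of bounded in-degree needs $\Omega(\sqrt{\log n/\log\log n})$ amortized steps per request.
- The same lower bound for MARK holds for every pointer machine that writes each node a bounded number of times. This covers strict and lazy functional programs.

The lower bounds hold even if the machine is nonuniform, stores $(\log n)^{O(1)}$ bits in every node, and computes on those bits for free.

### 1.4 Roadmap

Section 2 defines the machines and the problems. Section 3 proves the bound for SUM from a general lemma. Section 4 applies the same lemma to MARK. Section 5 proves the lemma, and Section 6 lists open problems. Appendix A checks that the classical models are special cases of ours.

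## 2 Background

Fix a constant $d\ge2$ and a word size $w=(\log n)^{O(1)}$. A *pointer machine* has a $w$-bit state, $d$ pointer registers, and an initially empty memory of nodes. Each node has $w$ data bits and $d$ pointer fields. Pointers may be null. The *name* of a node is the number of the step that created it. Its *record* consists of its name, its data, and the names in its pointer fields. A node is *held* if a register points to it.

In one step the machine updates its state and does one of the following.

1. It reads the next request into its state, or prints a bit.
2. It sets a register to null, to the value of another register, or to the value of a pointer field of a held node.
3. It *writes* a node. Either it creates a node and places it in a register, or it overwrites a held node. The data written is arbitrary. Every pointer written is null or comes from a register.

The step taken may be any function of $n$, the step number, the state, the registers, the records of the held nodes, and a random string. The machine can see names, but it cannot turn a name into a pointer.

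The machine has *bounded in-degree* if at all times at most $d$ pointer fields point to any one node. It has *bounded writes* if every node is written at most $d$ times, counting its creation.

**The problem SUM.** The requests act on a bit array $A$, initially empty, whose current length is $K$. They also act on integers $x,i,\alpha_0,\alpha_1,\dots$, initially zero. For $b\in\{0,1\}$ the requests are:

| Request | Effect |
|---|---|
| append-$b$ | append $b$ to $A$ |
| digit-$b$ | $x\gets(2x+b)\bmod K$ |
| store | $\alpha_i\gets x$; $\ x\gets0$; $\ i\gets i+1$ |
| choose-$b$ | $x\gets(x+b\alpha_i)\bmod K$; $\ i\gets i+1$ |
| print | print $A[x]$; $\ x\gets0$; $\ i\gets0$ |

While $A$ is empty, requests other than append are ignored. Each reduction modulo $K$ takes one comparison and at most one subtraction, so a RAM solves SUM in real time.

**The problem MARK.** The requests act on six variables, initially null, and on a collection of cells. Each cell has two pointers and a mark bit. A request can:

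- put a new cell, with null pointers and mark $0$, in a variable;
- copy one variable to another;
- load a variable from a pointer of the cell in a variable, or store a variable there;
- set, clear or print the mark of the cell in a variable.

Requests that dereference null are ignored. A pointer machine solves MARK in real time by executing the requests literally.

## 3 An $\Omega(\sqrt{\log n/\log\log n})$ Lower Bound Without Arrays

**Theorem 1.** *Every pointer machine that solves SUM takes $\Omega(n\sqrt{\log n/\log\log n})$ expected steps on some sequence of $n$ requests.*

The difficulty is that spelling out an array index takes about $\log n$ requests, which leaves the machine time to walk down a trie. We therefore specify indices in two stages. A long *header* selects a set of indices that is too large to prefetch. A short *query* then selects one member of that set.

Throughout, $k$ is a sufficiently large integer, and
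$$K=2^k,\qquad \ell=\big\lceil\sqrt{k\log k}\,\big\rceil,\qquad B=\lceil K/(k\ell)\rceil,\qquad [K]=\{0,\dots,K-1\}.$$
We often use that $k^{O(1)}=2^{o(\ell)}$ and $2^\ell=K^{o(1)}$.

A family $(h_\sigma)_{\sigma\in\Sigma}$ of injections $\{0,1\}^\ell\to[K]$, with $|\Sigma|\le K^\ell$, is *spreading* if for every $S\subseteq[K]$ with $|S|\le K/4^\ell$,
$$\Pr_{\sigma\in\Sigma}\Big[\,|h_\sigma^{-1}(S)|>2^{\ell/4}\Big]\le 1/K. \tag{1}$$
We call $\sigma$ a *seed*.

A *test sequence* for such a family consists of a fixed preamble followed by $R\le K^3$ rounds, and has total length $K^{O(1)}$.

- A *round* is a string of requests determined by an array $A\in\{0,1\}^K$, followed by $B$ blocks.
- A *block* is a header determined by a seed $\sigma$, followed by $k$ queries.
- A *query* is a string of requests determined by some $y\in\{0,1\}^\ell$. Its last request is its only print request, and the correct answer is $A[h_\sigma(y)]$.

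All arrays, seeds and strings $y$ are independent and uniform. The number of queries is $q=RBk$, so $RK/\ell\le q\le RK$. A round, block or query *starts* just before the step that reads its first request.

Fix a block, and let $G$ be the memory when it starts, viewed as a directed graph. A node of $G$ is *fresh* if it has been written since the current round started. The *exposure* of the block is
$$X=\sum_{u\in G}\ \sum_{v\text{ fresh}}d^{-3\operatorname{dist}_G(u,v)},$$
where distances are directed from $u$ to $v$ and unreachable pairs contribute zero. Exposure measures how much of the memory is close to information about the current array.

The theorem rests on two lemmas.

**Lemma 1.** *For $\alpha\in[K]^\ell$ let $h_\alpha(y)=\sum_i y_i\alpha_i\bmod K$. The injective maps $h_\alpha$ form a spreading family. Moreover, (1) holds for them with $1/(2K)$ in place of $1/K$.*

**Lemma 2.** *Let a pointer machine take $T$ steps on a test sequence, answering each query correctly with probability at least $2/3$. Suppose that in every execution the average exposure of the blocks is at most $2dT/R$. Then $\mathbb E[T]\ge qk/(8000\log d)$.*

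*Proof of Theorem 1 assuming Lemmas 1 and 2.* Use the family of Lemma 1, an empty preamble and $R=1$. The round begins by appending the $K$ bits of $A$. A header enters each $\alpha_i$ with $k$ digit requests and a store, and ends with a print that resets $i$. A query consists of $\ell$ choose requests and a print. The total length is $\Theta(K)$.

There are at most $T$ nodes, and at most $d^s$ nodes lie at distance $s$ from any one of them. Every block therefore has exposure at most $T\sum_{s\ge0}d^sd^{-3s}\le2T$. Lemma 2 gives $\mathbb E[T]=\Omega(Kk/\ell)$.

Given $n$, take the largest $k$ for which the sequence has length at most $n$, and pad the sequence at the end. Then $K=\Theta(n)$ and $k/\ell=\Theta(\sqrt{\log n/\log\log n})$. ∎

Lemma 2 is proved in Section 5.

### 3.1 Proof of Lemma 1

Choose $\alpha$ uniformly from $[K]^\ell$. For $y\ne y'$, some $\alpha_i$ has coefficient $\pm1$ in $h_\alpha(y)-h_\alpha(y')$, so this difference is uniform modulo $K$. Hence $h_\alpha$ is injective with probability at least $1-4^\ell/K\ge1/2$.

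Fix $S$ with $|S|\le K/4^\ell$, and let $j=\lceil\ell/4\rceil$. If $h_\alpha^{-1}(S)$ has more than $2^{\ell/4}$ elements, then it contains $j$ vectors that are linearly independent over $\mathbb F_2$.

Fix any $j$ such vectors. Their matrix has a $j\times j$ submatrix with odd determinant, which is invertible modulo $K$. Their images under $h_\alpha$ are therefore independent and uniform, and they all lie in $S$ with probability at most $4^{-\ell j}$. A union bound over at most $2^{\ell j}$ choices gives
$$\Pr\Big[\,|h_\alpha^{-1}(S)|>2^{\ell/4}\Big]\le2^{-\ell^2/4}\le K^{-(\log k)/4}\le\frac1{4K}.$$
Conditioning on injectivity at most doubles this probability. ∎

## 4 Going from Arrays to Sharing and Mutation

**Theorem 2.** *Every pointer machine that solves MARK, and has either bounded in-degree or bounded writes, takes $\Omega(n\sqrt{\log n/\log\log n})$ expected steps on some sequence of $n$ requests.*

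An unrestricted pointer machine can tabulate a spreading family once, with every table entry pointing to one of $K$ cells. Rewriting those cells then updates the whole table. We show that neither restricted machine can imitate this.

**Lemma 3.** *There is a spreading family with $\Sigma=\{0,1\}^{3k}$.*

**Lemma 4.** *If a machine with bounded in-degree or bounded writes takes $T$ steps on a test sequence, then the average exposure of the blocks is at most $2dT/R$.*

*Proof of Theorem 2 assuming Lemmas 2, 3 and 4.* Use the family of Lemma 3. The preamble builds two complete binary trees.

- The first has depth $k$. Its $K$ leaves, which we call *targets*, are linked into a list.
- The second has depth $3k+\ell$. Its leaf at path $(\sigma,y)$ points to target $h_\sigma(y)$.

Each cell and each link can be made with $O(k)$ requests by descending from the roots. So the preamble has length $O(K^32^\ell k)=O(K^4)$.

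Take $R=K^3$ rounds. A round walks along the targets and sets their marks to the bits of $A$. A header descends the second tree along $\sigma$ and keeps the resulting cell in a variable. A query descends from that cell along $y$, follows the pointer to the target, and prints its mark. A round has $\Theta(K)$ requests, so the total length is $\Theta(K^4)$.

Lemmas 2 and 4 give $\mathbb E[T]=\Omega(K^4k/\ell)$. Choose $k$ and pad as in the proof of Theorem 1. ∎

### 4.1 Proof of Lemma 3

Draw $K^3$ members of the family of Lemma 1 independently. For a fixed $S$ with $|S|\le K/4^\ell$, each member has $|h^{-1}(S)|>2^{\ell/4}$ with probability at most $1/(2K)$. By the Chernoff bound, more than $K^2$ of them do so with probability at most $e^{-K^2/6}$. There are at most $2^K$ sets $S$, so some outcome satisfies (1) for all of them. ∎

### 4.2 Proof of Lemma 4

Let $F_i$ be the set of nodes written during round $i$, and let $X_i$ be the largest exposure of a block in that round. It suffices to show that $\sum_iX_i\le2dT$.

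Suppose the in-degree is bounded. For each $v$, at most $d^s$ nodes $u$ have $\operatorname{dist}_G(u,v)=s$. Hence $X_i\le2|F_i|$. A step writes at most one node, so $\sum_iX_i\le2T$.

Suppose instead that the writes are bounded. Let $\Gamma$ be the graph of all nodes ever created, with an edge from $u$ to $v$ if $u$ ever points to $v$. It has at most $T$ nodes and out-degree at most $d^2$. Each memory $G$ is a subgraph of $\Gamma$, and each node belongs to at most $d$ of the sets $F_i$. Therefore
$$\sum_iX_i\ \le\ d\sum_{u,v\in\Gamma}d^{-3\operatorname{dist}_\Gamma(u,v)}\ \le\ dT\sum_{s\ge0}d^{2s}d^{-3s}\ \le\ 2dT.\qquad∎$$

## 5 The $\Omega(\log n)$ Lower Bound per Query

We now prove Lemma 2, by showing that a faster machine would compress the random array $A$.

While reading a block, the machine visits only $k^{O(1)}$ nodes. A query continues from these nodes along short and long excursions. All possible short excursions together cover far fewer nodes than there are possible queries, so we can afford to write those nodes down. A fast query makes few long excursions, so many queries start their long excursions at exactly the same places. A small random sample of the memory contains the neighborhoods of those places for many seeds, and each such seed reveals many bits of $A$.

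Set
$$\varepsilon=\frac1{80\log d},\qquad r=\Big\lfloor\frac{\ell}{4\log d}\Big\rfloor,\qquad\text{so that}\quad d^{r}\le2^{\ell/4}<d^{r+1}.$$
Suppose for a contradiction that $\mathbb E[T]<\varepsilon qk/100$.

Pick one of the $q$ queries uniformly. Let $A$, $\sigma$ and $y$ be its array, seed and string. Call it *successful* if all of the following hold.

- **(a)** Its block has exposure $X\le k^2K$.
- **(b)** When the query starts, the machine has taken at most $K^5$ steps in total, and at most $k^3$ steps in the current block.
- **(c)** The query is *fast*: its answer is printed within $\varepsilon k$ steps of its start.
- **(d)** The answer is correct.

We have $\mathbb E[X]\le2dkK$ and $\mathbb E[T]\le kK^4$. The chosen block takes at most $k^2$ expected steps, and the chosen query takes at most $\varepsilon k/100$. By Markov's inequality, the query is successful with probability at least $2/3-1/100-o(1)\ge0.65$.

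Fix the position of the query, the machine's random string, and all random choices in the input other than $A$, $\sigma$ and $y$, so that this probability remains at least $0.65$. Now:

- the memory $G_0$ at the start of the round is fixed;
- the memory $G$ at the start of the block depends only on $A$;
- the configuration at the start of the query depends only on $(A,\sigma)$.

Call $(A,\sigma)$ *good* if at least $0.6\cdot2^\ell$ strings $y$ are successful. By averaging, at least $1/8$ of all pairs are good. Call $A$ *good* if $(A,\sigma)$ is good for at least $1/16$ of the seeds. Then at least $1/16$ of all arrays are good.

A good pair satisfies (a) and (b), so its records have $k^{O(1)}$ bits each. Let $N_s(u)$ be the set of nodes within distance $s$ from $u$ in $G$. It has at most $d^{s+1}$ elements.

**Lemma 5.** *For every good pair $(A,\sigma)$ there are*

- *a set $P$ of pairs $(u,s)$, with $u\in G$ and $s>r$ an integer, such that $\sum_{(u,s)\in P}s\le\varepsilon k$;*
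- *a set $Y\subseteq\{0,1\}^\ell$ with $|Y|\ge2^{\ell/2}$, on at least $55\%$ of which the machine answers correctly;*
- *a hint of $2^{\ell/4}k^{O(1)}$ bits, which includes $P$.*

*A procedure that does not depend on $(A,\sigma)$ computes $Y$ and the machine's answers on $Y$ from the hint and the $G$-records of the nodes in $\bigcup_{(u,s)\in P}N_s(u)$.*

Fix these objects for every good pair. For a good $A$, say that a set $C$ of fresh nodes *covers* $\sigma$ if $(A,\sigma)$ is good and $C$ contains every fresh node of $N_s(u)$, for every $(u,s)$ in the corresponding set $P$.

**Lemma 6.** *For every good $A$ there is a set $C$ of fresh nodes that covers more than a $1/K$ fraction of the seeds, and whose $G$-records form a self-delimiting list of at most $K/8^\ell$ bits.*

*Proof of Lemma 2 assuming Lemmas 5 and 6.* We encode every good $A$. The decoder knows the machine, the family, and everything fixed above, including $G_0$.

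First write the records of $C$. Then set $S=\emptyset$, and repeat the following while $|S|\le K/4^\ell$.

1. Choose a covered seed $\sigma$ with $|h_\sigma^{-1}(S)|\le2^{\ell/4}$. One exists by (1) and Lemma 6.
2. Write $\sigma$, its hint, and the subset of its set $Y$ on which the machine is wrong.
3. Add $h_\sigma(Y)$ to $S$.

Finally, write the $K-|S|$ bits of $A$ outside $S$.

The decoder can follow each iteration. For $(u,s)\in P$, a node of $N_s(u)$ is either listed in $C$, or is not fresh and has the same record in $G$ as in $G_0$. A breadth-first search from $u$ therefore recovers all the records of $N_s(u)$. Lemma 5 then gives $Y$ and the machine's answers. After correcting the wrong answers, the decoder knows $A$ on $h_\sigma(Y)$. It also knows $S$, so it knows when the loop ends.

It remains to count bits. Since $h_\sigma$ is injective, an iteration adds at least $|Y|-2^{\ell/4}=(1-o(1))|Y|$ elements to $S$. The seed and the hint take $2^{\ell/4}k^{O(1)}=o(|Y|)$ bits. The set of errors has at most $0.45|Y|$ elements. It therefore takes at most $H(0.45)|Y|+1$ bits, where $H$ is the binary entropy function and $H(0.45)<0.993$. So each iteration spends at most $0.995$ bits per new element of $S$.

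At the end $|S|>K/4^\ell$, and the total length is at most
$$K/8^\ell+0.995|S|+(K-|S|)\ \le\ K+K/8^\ell-0.005\,K/4^\ell\ \le\ K-10.$$
There are fewer than $2^{K-9}$ strings this short, but at least $2^{K-4}$ good arrays. This is a contradiction. ∎

### 5.1 Proof of Lemma 5

Let $V$ be the set of nodes held at any time from the start of the block to the start of the query. By (b), $|V|\le k^3+d$. When the query starts, every node outside $V$ still has its $G$-record.

**Excursions.** Consider a fast query $y$. Call a node of $G$ *new* if it is outside $V$ and is held at some time during the query. A new node $z$ first enters a register from a pointer field of some node, which we call its *parent*.

That pointer was not written after the block started, since otherwise $z$ would have been held earlier. Hence it is an edge of $G$. In particular, the parent is a node of $G$, and it is either in $V$ or an earlier new node.

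The new nodes thus form a forest. The root of each tree has its parent in $V$, and we call this parent the *anchor* of the tree. A tree with $s$ nodes and anchor $u$ lies in $N_s(u)$. The trees have at most $\varepsilon k$ nodes in total, because each new node costs a step.

The *signature* of $y$ is the set of pairs $(u,s)$ arising from trees with $s>r$ nodes.

**A popular signature.** A signature has at most $\varepsilon k/(r+1)$ elements, each chosen from fewer than $k^5$ pairs. The logarithm of the number of signatures is therefore at most
$$\frac{5\varepsilon k\log k}{r+1}\ \le\ \frac{20\varepsilon(\log d)\,k\log k}{\ell}\ \le\ \frac\ell4 .$$

Group the fast queries by signature. The groups of size less than $2^{\ell/2}$ contain at most $2^{3\ell/4}$ queries in total. If every other group had less than $55\%$ correct answers, there would be at most $0.55\cdot2^\ell+2^{3\ell/4}<0.6\cdot2^\ell$ successful queries, and $(A,\sigma)$ would not be good.

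So some group $Y$ has size at least $2^{\ell/2}$ and at least $55\%$ correct answers. Let $P$ be its signature.

**The hint.** The hint consists of:

- the set $P$;
- the step number, the state, the registers, and the records of $V$, all taken at the start of the query;
- the $G$-records of $N_r(u)$ for every $u\in V$ that is a node of $G$.

Its length is at most $|V|\,d^{r+1}k^{O(1)}=2^{\ell/4}k^{O(1)}$. We pad all hints to the same length.

From the hint and the given records, the procedure knows the set
$$Z=V\ \cup\bigcup_{u\in V\cap G}N_r(u)\ \cup\bigcup_{(u,s)\in P}N_s(u),$$
together with the record of each of its nodes at the start of the query. It simulates the machine on every $y\in\{0,1\}^\ell$. It abandons a simulation that runs for more than $\varepsilon k$ steps, or that reaches a node which is neither in $Z$ nor created during the query.

A simulation that is not abandoned is exact, so it yields the machine's answer and the signature of $y$. No simulation of a $y\in Y$ is abandoned, because both its small trees and its large trees lie in $Z$. Thus $Y$ is precisely the set of strings whose simulation finishes with signature $P$. ∎

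### 5.2 Proof of Lemma 6

For every node $u\in G$ and every integer $s$ with $r<s\le\varepsilon k$, select the pair $(u,s)$ independently with probability $d^{-16s}$. Let $C$ consist of the fresh nodes that lie in $N_s(u)$ for some selected pair $(u,s)$.

By the definition of exposure, at most $d^{3s}X$ pairs $(u,v)$ have $v$ fresh and $v\in N_s(u)$. Using (a),
$$\mathbb E|C|\ \le\ X\sum_{s>r}d^{-13s}\ \le\ 2k^2K\cdot2^{-13\ell/4}.$$

Fix a seed $\sigma$ with $(A,\sigma)$ good, and let $P$ be its set from Lemma 5. All pairs of $P$ are selected with probability at least $d^{-16\varepsilon k}=K^{-1/5}$. In that case $C$ covers $\sigma$.

Condition on this event. The other pairs are selected with the same probabilities as before, and the pairs of $P$ contribute at most $k\,d^{\varepsilon k+1}=kdK^{1/80}$ nodes. By Markov's inequality, with conditional probability at least $1/2$,
$$|C|\le4k^2K\cdot2^{-13\ell/4}+2kdK^{1/80}.$$
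Call $C$ *small* if this inequality holds. Records have $k^{O(1)}$ bits, so a small $C$ can be listed, together with its size, in at most $K/8^\ell$ bits.

At least $1/16$ of the seeds form a good pair with $A$. For a uniform seed $\sigma$, the probability that $C$ is small and covers $\sigma$ is therefore at least $K^{-1/5}/32>1/K$. Hence some small $C$ covers more than a $1/K$ fraction of the seeds. ∎

## 6 Conclusion

None of arrays, sharing and mutation can in general be removed at constant cost, even with the help of randomness and polylogarithmically many extra bits per node. The worst-case price of each lies between $\Omega(\sqrt{\log n/\log\log n})$ and $O(\log n)$.

Closing this gap remains open. Our argument stops at the square root because shorter queries can have more signatures than there are queries. The argument also depends on the problems being online, and it says nothing about machines that see their whole input in advance.

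## A Settling the Classical Questions

Each model below runs on the machine of Section 2 with constant overhead, for a constant $d$ that depends on the program. Requests can be written as fixed-length bit strings, so the results also hold for binary input.

**Schönhage machines.** An instruction follows a bounded number of pointers from a center node. It then creates a node, redirects a pointer, moves the center, or tests two nodes for equality. This takes $O(1)$ of our steps. By Theorem 1, these machines cannot simulate RAMs with addition, subtraction and comparison in real time, or even online with constant amortized overhead. They do solve MARK in real time, by representing a mark as a pointer to one of two special nodes.

**Kolmogorov–Uspensky machines.** The memory is a labeled graph of bounded degree, and a step replaces a neighborhood of constant radius around the active node. Represent each edge by two opposite pointers, and use enough registers to hold that neighborhood. Erase the pointers of deleted edges before writing those of new ones. The result is a machine of bounded in-degree. By Theorem 2, Kolmogorov–Uspensky machines cannot simulate Schönhage machines in real time.

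**Pure Lisp.** A cons cell is written only when it is created. Environments and the control stack can be kept as lists of such cells. Theorem 2 therefore applies, whereas impure Lisp solves MARK in real time. This gives a separation without Pippenger's assumption that the input is symbolic.

**Lazy evaluation.** Measure time by the transitions of a standard call-by-need machine, such as Sestoft's [Ses97], on a program with no mutable references or primitive arrays. Environments and the stack are again lists that are never overwritten. A suspension changes at most four times: when it is allocated, when a recursive binding fills it in, when its evaluation begins, and when its value replaces it. The input is a stream whose cells read a request when first forced. This is a machine with bounded writes, so Theorem 2 applies to lazy programs as well.
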